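\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{\sc Example}
\newtheorem{de}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\db}{\bar\partial_b}
\newcommand{\Y}{\mathcal Y}

\begin{document}
\title[Paneitz operators and K\"ahler fillings]{Non-negativity of the CR Paneitz operator and complete K\"ahler fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32V05, 32V15; Secondary 32D10, 32Q15}

\begin{abstract}
Let $M$ be a strictly pseudoconvex CR three-manifold, not necessarily compact. We prove that the CR Paneitz operator of $M$ is non-negative if and only if $M$ is the boundary of a complex surface whose interior carries a complete K\"ahler metric. For a hypersurface in $\C^2$, this means that $M$ is part of the boundary of a domain of holomorphy spread over $\C^2$. It follows that non-negativity persists along every compactly supported deformation through strictly pseudoconvex hypersurfaces, however large. Without compact support, an arbitrarily small real-analytic embedded deformation can destroy it.
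\end{abstract}

\maketitle

\section{Introduction}

Our conventions for pseudohermitian geometry are those of Lee \cite{Le}. Let $(M,J,\theta)$ be a smooth, strictly pseudoconvex, three-dimensional pseudohermitian manifold without boundary. We do not assume that $M$ is compact, connected or complete. Let $\{T,Z_1,Z_{\bar1}\}$ be a local frame in which $T$ is the Reeb field and $Z_1$ spans $T_{1,0}$. We normalize it so that the dual coframe satisfies
\begin{equation}\label{structure}
d\theta=i\theta^1\wedge\theta^{\bar1},\qquad
d\theta^1=\theta^1\wedge\theta_1{}^1+A_{\bar1\bar1}\,\theta\wedge\theta^{\bar1}.
\end{equation}
Here $\theta_1{}^1$ is the Tanaka--Webster connection form and $A_{11}$ is the torsion. The Webster curvature is denoted by $R$, and the indices $0,1,\bar1$ denote covariant derivatives. The $L^2$ product $\langle\ ,\ \rangle$ and norm $\|\cdot\|$ are taken with respect to $\theta\wedge d\theta$. We put
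\[
\db f=f_{\bar1}\theta^{\bar1},\qquad \db^*(\eta_{\bar1}\theta^{\bar1})=-\eta_{\bar1,1},\qquad \Box_b=\db^*\db .
\]
The CR pluriharmonic functions are the real functions annihilated by
\[
P_3f=(f_{\bar111}+iA_{11}f_{\bar1})\theta^1 .
\]
The conjugate operator is $\overline P_3f=(f_{1\bar1\bar1}-iA_{\bar1\bar1}f_1)\theta^{\bar1}$, and the CR Paneitz operator is
\[
P_4f=(f_{\bar111}+iA_{11}f_{\bar1})_{,\bar1}=-\db^*\overline P_3f .
\]
It is real and symmetric \cite{GL}.

\begin{de}
We write $P_4\geq0$ if $\langle P_4f,f\rangle\geq0$ for all $f\in C_c^\infty(M)$. The \emph{index} of $P_4$ on an open set $U$ is the supremum of the dimensions of the subspaces of $C_c^\infty(U)$ on which this form is negative definite.
\end{de}

By the transformation law in \cite[Lemma 7.4]{H}, the form $\langle P_4f,f\rangle$ does not depend on $\theta$.

The question of which CR structures satisfy $P_4\geq0$ was taken up by Chanillo, Chiu and Yang. In \cite{CCY1} they showed that a closed manifold with $P_4\geq0$ and $R>0$ is embeddable. In \cite[Theorem 1.7]{CCY2} they considered a real-analytic path $J_t$ of structures on a closed manifold, each embedded in $\C^2$. They proved that $P_4^t\geq0$ for small $t$, provided that $P_4^0\geq0$ and that the kernel of $P_4^0$ consists of the CR pluriharmonic functions. Case, Chanillo and Yang \cite{CaCY} treated long paths, assuming uniformly positive Webster curvature and stability of the CR pluriharmonic functions. Takeuchi then dispensed with the deformation.

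\begin{thm}[{\cite[Theorem 1.1]{T1}}]\label{tak}
If $M$ is closed and embeddable in some $\C^N$, then $P_4\geq0$, and the kernel of $P_4$ consists of the CR pluriharmonic functions.
\end{thm}

The negative spectrum of closed non-embeddable manifolds is studied in \cite{T2,HT,T4}, and \cite{T3} is a survey. Our aim is to remove the compactness hypothesis and to find exactly when $P_4\geq0$. The following example shows that neither the theorem of \cite{CCY2} nor Theorem \ref{tak} can be carried over as it stands.

\begin{exa}\label{spiral}
Let $M=(0,2\pi)\times(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(\phi,x_1,x_2)$. Put $n(\phi)=(\cos\phi,\sin\phi)$ and
\[
\gamma_t(\phi)=(1+t^2\phi)\,n(\phi)+t^2n'(\phi),\qquad
\Phi_t=\big(e^{\gamma_t^1+ix_1},e^{\gamma_t^2+ix_2}\big).
\]
The maps $\Phi_t$ embed $M$ in $\C^2$. They induce a real-analytic family of strictly pseudoconvex structures, all with the contact form $\cos\phi\,dx_1+\sin\phi\,dx_2$. We show in Section \ref{hyp} that $P_4^0\geq0$, while $P_4^t$ has infinite index for every $t\neq0$.
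\end{exa}

The correct hypothesis concerns the complex surface which $M$ bounds.

\begin{de}
A \emph{filling} of $M$ is a manifold with boundary $\overline Y=Y\cup M$, with an integrable complex structure that is smooth up to the boundary $M$, induces the given CR structure, and has the interior $Y$ on the pseudoconvex side. It is a \emph{complete K\"ahler filling} if $Y$ admits a complete K\"ahler metric.
\end{de}

Manifolds are Hausdorff and second countable. We do not require $\overline Y$ to be compact, and we impose no curvature bound or asymptotic condition on the metric.

\begin{de}
A CR line bundle on $M$ has \emph{enough sections} if the following two conditions hold.
\begin{enumerate}
\item[(i)] For all $p\neq q$, some continuous CR section vanishes at $q$ but not at $p$.
\item[(ii)] For every $p$, some continuous CR section is not differentiable at $p$.
\end{enumerate}
The sections are defined on all of $M$ and are CR in the sense of distributions. For the trivial bundle we say that $M$ has \emph{enough CR functions}.
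\end{de}

We can now state the main result.

\begin{thm}\label{main}
For any strictly pseudoconvex CR three-manifold $M$, the following are equivalent.
\begin{enumerate}
\item $P_4\geq0$.
\item $M$ has a complete K\"ahler filling.
\item $P_4$ has finite index on every open set $U\Subset M$.
\item For every open $U\Subset M$ there is a constant $C$ such that
\[
\|\db f\|\leq C\|\Box_bf\|\qquad\text{for all } f\in C_c^\infty(U).
\]
\item There is a smooth CR immersion $\Phi:M\to\CP^N$, for some $N$, such that $\Phi^*\mathcal O(1)$ has enough sections.
\end{enumerate}
When these conditions hold, one can take $N=3$ in {\rm(5)}.
\end{thm}

\begin{cor}\label{examples}
We have $P_4\geq0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $M$ is the smooth strictly pseudoconvex part of the boundary of a pseudoconvex domain in a Stein surface. The domain may be unbounded, and the rest of its boundary is arbitrary.
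\item[(b)] $M$ is the quotient of the domain of discontinuity in $S^3$ of a torsion-free discrete subgroup of $PU(2,1)$.
\item[(c)] $M$ is a CR submanifold, not necessarily closed, of the boundary of a strongly convex domain in some $\C^N$.
\end{enumerate}
\end{cor}

\begin{rem}
On a closed embeddable manifold, condition (4) is Kohn's closed range theorem \cite{K2}. Thus Theorem \ref{main} contains the non-negativity statements of \cite{CCY2,CaCY,T1}. Its proof does not use them. Nor does it use the theorems of Harvey--Lawson and Lempert, which supply the filling in \cite{T1} and require $M$ to be closed.
\end{rem}

For hypersurfaces of $\C^2$, the setting of \cite{CCY2}, we can say more.

\begin{thm}\label{main2}
Let $\Phi:M\to\C^2$ be a CR immersion. The following are equivalent.
\begin{enumerate}
\item[(a)] $P_4\geq0$.
\item[(b)] $M$ has enough CR functions.
\item[(c)] $M$ has a filling $\overline Y$ such that $Y$ is Stein and $\Phi$ extends to a smooth immersion $\overline Y\to\C^2$ which is holomorphic on $Y$.
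\item[(d)] Every open set $U\Subset M$ is CR equivalent to an open subset of a closed, embeddable, strictly pseudoconvex CR manifold.
\end{enumerate}
\end{thm}

This gives a deformation theorem with no assumption of compactness, analyticity or smallness, and no assumption on the kernel.

\begin{cor}\label{deform}
Let $\Phi_t:M\to\C^2$, $0\leq t\leq1$, be strictly pseudoconvex immersions which depend continuously on $t$ in the $C^\infty$ topology and are independent of $t$ outside a compact set. If $P_4^0\geq0$, then $P_4^t\geq0$ for all $t$.
\end{cor}

By Example \ref{spiral}, neither the compact support nor the hypothesis at $t=0$ can be dropped. Another consequence is that the sign of $P_4$ on coverings, finite or infinite, is decided by topology.

\begin{cor}\label{cover}
Let $\Omega\subset\C^2$ be a smoothly bounded strictly pseudoconvex domain, and let $M\to\partial\Omega$ be a connected covering. Then $P_4\geq0$ on $M$ if and only if the covering extends to an unramified covering of $\overline\Omega$. In particular, $P_4\geq0$ on the universal cover if and only if $\pi_1(\partial\Omega)\to\pi_1(\overline\Omega)$ is an isomorphism.
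\end{cor}

In Section \ref{kahler} we prove that (2) implies (1) in Theorem \ref{main}. The boundary identity used there, and the idea of combining it with harmonic extension in the manner of Siu and Sampson, are Takeuchi's \cite{T1}. We replace his asymptotic analysis by an $L^2$ Liouville argument of the type in \cite{Y}, which needs only completeness.

In Section \ref{canonical} we start from the Bochner formula of \cite{CCY1} and produce global closed sections of the canonical bundle. We do so by correcting approximate peak sections, as Boutet de Monvel \cite{BdM} did for functions. The use of closed sections in embedding problems goes back to Jacobowitz \cite{J}; a single one does not suffice, by a recent example of Curry \cite{Cu}.

In Section \ref{filling} we obtain the filling by analytic continuation of these sections. Section \ref{hyp} treats hypersurfaces of $\C^2$. For the classical relation between complete K\"ahler metrics and domains of holomorphy, see Grauert \cite{G} and Ohsawa \cite{O}. We use the fact that every Stein manifold has a complete K\"ahler metric \cite{G}.

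\section{Boundaries of complete K\"ahler surfaces}\label{kahler}

We need the commutation relations of \cite[Lemma 2.3]{Le}. For a function $f$ and a $(0,1)$-form $\eta$,
\begin{equation}\label{comm}
\begin{gathered}
f_{1\bar1}-f_{\bar11}=if_0,\qquad f_{0\bar1}-f_{\bar10}=A_{\bar1\bar1}f_1,\\
\eta_{\bar1,\bar11}-\eta_{\bar1,1\bar1}=-i\eta_{\bar1,0}+R\eta_{\bar1}.
\end{gathered}
\end{equation}
They give
\begin{equation}\label{P3}
\overline P_3f=(f_{\bar11\bar1}+if_{\bar10})\theta^{\bar1}
=(2f_{\bar11\bar1}-f_{\bar1\bar11}+Rf_{\bar1})\theta^{\bar1}.
\end{equation}
On a complex surface we put $d^c=\frac i2(\bar\partial-\partial)$.

In the next two propositions, $W$ is a closed subset of a complex surface $Y$ with smooth strictly pseudoconvex boundary $M$. Functions in $C_c^\infty(W)$ need not vanish on $M$.

\begin{prop}\label{stokes}
If $F\in C_c^\infty(W)$ is real and $u=F|_M$, then
\[
\langle P_4u,u\rangle\geq-\int_Wdd^cF\wedge dd^cF .
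\]
\end{prop}

\begin{proof}
Following \cite[Section 3]{T1}, consider the real form
\begin{align*}
\alpha&=\tfrac i2(u_{\bar1}\theta^{\bar1}-u_1\theta^1)-\tfrac12(u_{1\bar1}+u_{\bar11})\theta\\
&=-\tfrac i2du+iu_{\bar1}\theta^{\bar1}-u_{\bar11}\theta .
\end{align*}
From the second expression, \eqref{structure} and \eqref{P3}, we get $d\alpha=\theta\wedge(P_3u+\overline P_3u)$. Hence
\[
\int_M\alpha\wedge d\alpha=\operatorname{Re}\,\langle\overline P_3u,\db u\rangle=-\langle P_4u,u\rangle .
\]
The pullback of $d^cF$ to $M$ agrees with $\alpha$ on $\ker\theta$, so it equals $\alpha+\mu\theta$ for a real $\mu\in C_c^\infty(M)$. Since $W$ is the pseudoconvex side, $\theta\wedge d\theta$ gives the boundary orientation. Stokes' theorem and the identity $\theta\wedge d\alpha=0$ now give
\[
\int_W(dd^cF)^2=\int_M(\alpha+\mu\theta)\wedge d(\alpha+\mu\theta)
=-\langle P_4u,u\rangle+\|\mu\|^2 .\qedhere
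\]
\end{proof}

\begin{prop}\label{inside}
If $Y$ has a complete K\"ahler form $\omega$, then $P_4\geq0$ on $M=\partial W$.
\end{prop}

\begin{proof}
We may assume that $W$ is connected and $M\neq\emptyset$. Define $\Delta$ by $dd^cF\wedge\omega=(\Delta F)\omega^2$. Because $\omega$ is K\"ahler, $\Delta$ is a constant multiple of the Laplace--Beltrami operator. If $a,b$ are the eigenvalues of $dd^cF$ with respect to $\omega$, then $(dd^cF)^2=ab\,\omega^2$ and $\Delta F=(a+b)/2$. Proposition \ref{stokes} therefore gives
\[
\langle P_4u,u\rangle\geq-\int_W(\Delta F)^2\omega^2
\]
for every real extension $F\in C_c^\infty(W)$ of a real $u\in C_c^\infty(M)$. Let $\mathcal D$ be the space of real $G\in C_c^\infty(W)$ which vanish on $M$. We may replace $F$ by $F-G$ for any $G\in\mathcal D$. So it suffices to show that $\Delta\mathcal D$ is dense in $L^2(W;\mathbb R)$.

Let $h\in L^2(W;\mathbb R)$ be orthogonal to $\Delta\mathcal D$. Then $h$ is harmonic in the interior. We claim that near each $p\in M$ it is of class $H^1$, with trace zero on $M$. Let $D$ be a compact, smoothly bounded neighborhood of $p$ in $W$. Let $\zeta$ be a cutoff, equal to $1$ near $p$ and supported in the interior of $D$ relative to $W$. If $G\in C^\infty(D)$ is real and vanishes on $\partial D$, then $\zeta G\in\mathcal D$, and so
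\[
\Big|\int_D\zeta h\,\Delta G\Big|=\Big|\int_Dh\,[\Delta,\zeta]G\Big|\leq C\|G\|_{H^1(D)} .
\]
By the Riesz theorem there is $h'\in H_0^1(D)$ with $\int_D(\zeta h-h')\Delta G=0$ for all such $G$. Every real smooth function on $D$ has the form $\Delta G$. Hence $\zeta h=h'$, which proves the claim.

By completeness there are compactly supported Lipschitz functions $\chi_k$ on $Y$, increasing to $1$ on $W$, with $|\nabla\chi_k|\leq1/k$. By the claim we may test the equation $\Delta h=0$ against $\chi_k^2h$. This gives
\[
\int_W\chi_k^2|\nabla h|^2\leq4\int_Wh^2|\nabla\chi_k|^2\longrightarrow0 .
\]
Thus $h$ is constant. It vanishes on $M$, so $h=0$.
\end{proof}

In a complete K\"ahler filling the boundary lies at infinity. We reach it by approximation from inside.

\begin{prop}\label{suff}
If $M$ has a complete K\"ahler filling, then $P_4\geq0$.
\end{prop}

\begin{proof}
Identify a neighborhood of $M$ in $\overline Y$ with $M\times[0,1)$, with coordinates $(x,s)$. Strict pseudoconvexity of a graph is an open condition on its $2$-jet at each point. Using a partition of unity, choose a smooth $\tau>0$ on $M$ whose $2$-jet is pointwise so small that the set $\{s\leq\tau(x)\}$ is closed in $\overline Y$ and all the graphs
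\[
M_\epsilon=\{s=\epsilon\tau(x)\},\qquad0<\epsilon\leq1,
\]
are strictly pseudoconvex. The set $W_\epsilon=\overline Y\setminus\{s<\epsilon\tau(x)\}$ is closed in $Y$ and has boundary $M_\epsilon$. By Proposition \ref{inside}, the Paneitz operator of $M_\epsilon$ is non-negative.

Transfer the CR structure of $M_\epsilon$, and the contact form $d^c(\epsilon\tau-s)$, to $M$ by projection. As $\epsilon\to0$ they converge, with all derivatives on compact sets, to the CR structure of $M$ and a contact form for it. For each fixed $f\in C_c^\infty(M)$, the inequality passes to the limit.
\end{proof}

\section{Closed sections of the canonical bundle}\label{canonical}

Pairing \eqref{P3} with $\db f$ gives the integrated Bochner formula of \cite{CCY1}. For complex-valued $f\in C_c^\infty(M)$,
\begin{equation}\label{bochner}
\langle P_4f,f\rangle=2\|\Box_bf\|^2-\|f_{\bar1\bar1}\|^2-\int_MR|f_{\bar1}|^2\,\theta\wedge d\theta .
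\end{equation}
For a $(0,1)$-form $\eta$ put
\[
\|\eta\|_1^2=\|\eta\|^2+\|\eta_{\bar1,1}\|^2+\|\eta_{\bar1,\bar1}\|^2 .
\]
On forms supported in a fixed compact set, this norm controls the Sobolev $H^{1/2}$ norm \cite{FS}. So a $\|\cdot\|_1$-bounded set of such forms is precompact in $L^2$.

\begin{prop}\label{index}
If $P_4$ has finite index on $U\Subset M$, then there is a constant $C$ with $\|\db f\|\leq C\|\Box_bf\|$ for all $f\in C_c^\infty(U)$.
\end{prop}

\begin{proof}
Suppose not. Then there are $f_j\in C_c^\infty(U)$ such that $\eta_j=\db f_j$ satisfies $\|\eta_j\|=1$ and $\|\db^*\eta_j\|\to0$. We may assume that $\eta_j$ converges weakly to some $\eta$. Then $\db^*\eta=0$, so $\langle\eta,\eta_j\rangle=0$ for every $j$, and therefore $\eta=0$. Thus no subsequence of $\eta_j$ converges in norm, which forces $\|\eta_j\|_1\to\infty$. By \eqref{bochner}, $\langle P_4f_j,f_j\rangle\to-\infty$.

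On the other hand, for each fixed $g\in C_c^\infty(U)$,
\[
\langle P_4g,f_j\rangle=-\langle\overline P_3g,\eta_j\rangle\longrightarrow0 .
\]
Hence any finite-dimensional negative definite subspace, including $\{0\}$, can be enlarged by adjoining $f_j$ for large $j$. So the index is infinite.
\end{proof}

To obtain sections on all of $M$ we need one estimate valid for all test functions.

\begin{de}
We say that $M$ satisfies the \emph{global estimate} if there are a constant $C$ and a countable family of smooth $(0,1)$-forms $e_k$, whose supports are compact and form a locally finite family, such that
\begin{equation}\label{global}
\|\db f\|^2\leq C\|\Box_bf\|^2+\sum_k|\langle\db f,e_k\rangle|^2\qquad\text{for all }f\in C_c^\infty(M).
\end{equation}
The family may be empty.
\end{de}

\begin{prop}\label{globalprop}
If $P_4\geq0$, then $M$ satisfies the global estimate.
\end{prop}

\begin{proof}
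Choose real functions $\chi_i\in C_c^\infty(M)$, $i\geq1$, with locally finite supports, such that $\sum\chi_i^2\geq2+|R|$. Let $(g_m)$ be an orthonormal basis of the $L^2$ $(0,1)$-forms consisting of smooth, compactly supported forms. Multiplication by $\chi_i$ is compact from $\|\cdot\|_1$ to $L^2$. So there is an integer $m_i$ such that
\[
\sum_{m>m_i}|\langle\chi_i\eta,g_m\rangle|^2\leq2^{-i}\|\eta\|_1^2
\]
for all smooth compactly supported $\eta$. Let $(e_k)$ enumerate the forms $\chi_ig_m$ with $m\leq m_i$. Applying Parseval's identity to $\chi_i\eta$ and summing over $i$, we get
\[
\int_M(2+|R|)|\eta|^2\leq\|\eta\|_1^2+\sum_k|\langle\eta,e_k\rangle|^2 .
\]
For $\eta=\db f$, the hypothesis and \eqref{bochner} give
\[
\|\eta\|_1^2\leq3\|\Box_bf\|^2+\int_M(1+|R|)|\eta|^2 .
\]
Together these yield \eqref{global} with $C=3$.
\end{proof}

The operator $\Box_b$ is not hypoelliptic. The following substitute goes back to Kohn \cite{K1}.

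\begin{prop}\label{regular}
If $v\in L^2(M)$ and $\Box_bv$ is smooth, then $\db v$ is smooth. For every compact $L\subset M$ there are $C$, $l$ and a compact $L'$, independent of $v$, such that
\[
\|\db v\|_{C^1(L)}\leq C\big(\|v\|+\|\Box_bv\|_{C^l(L')}\big).
\]
\end{prop}

\begin{proof}
On any closed pseudohermitian three-manifold, embeddable or not, there are Heisenberg pseudodifferential operators $E$ and $S$ such that $E\Box_b+S-I$ and $\db S$ are smoothing. See \cite[Proposition 25.4, Corollaries 25.64 and 25.67]{BG}, or the statement in \cite[Section 4]{T2}. These operators are pseudolocal.

By Darboux's theorem, a neighborhood of a given point of $M$ can be identified, with its contact form, with an open subset of $S^3$. After shrinking it, we can extend $J$ to the contact bundle of $S^3$. Let $\zeta$ be a cutoff supported in this neighborhood. Then $\db(\zeta v)$ and $\db E\Box_b(\zeta v)$ differ by a smooth form. So $\db v$ is smooth on the interior of $\{\zeta=1\}$. The estimate follows from the closed graph theorem, applied to $\db$ on the Fr\'echet space $\{v\in L^2(M):\Box_bv\in C^\infty(M)\}$.
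\end{proof}

The canonical bundle $K$ is the line bundle of $2$-forms spanned by $\theta\wedge\theta^1$. To a section $\sigma=\sigma_1\theta\wedge\theta^1$ we associate the $(0,1)$-form $b=\overline{\sigma_1}\,\theta^{\bar1}$. Then
\begin{equation}\label{dsigma}
d\sigma=\sigma_{1,\bar1}\,\theta\wedge\theta^1\wedge\theta^{\bar1}
=-\overline{\db^*b}\ \theta\wedge\theta^1\wedge\theta^{\bar1}.
\end{equation}
If $\sigma$ is smooth, closed and nowhere zero on an open set, then $g\sigma$ is closed there exactly when $g$ is a CR function.

\begin{prop}\label{correct}
Assume the global estimate. Let $\sigma$ be a continuous, compactly supported section of $K$ such that $d\sigma$ is smooth. Then there is a smooth section $r$ of $K$ with $d(\sigma+r)=0$ on $M$. It can be chosen so that for every compact $L$,
\[
\|r\|_{C^1(L)}\leq C\big(\|\sigma\|+\|d\sigma\|_{C^l(L')}\big),
\]
where $C$, $l$ and the compact set $L'$ do not depend on $\sigma$.
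\end{prop}

\begin{proof}
Let $b$ be the form associated with $\sigma$. By \eqref{global}, the rule
\[
\big(\Box_bf,\ (\langle\db f,e_k\rangle)_k\big)\longmapsto\langle\db f,b\rangle,\qquad f\in C_c^\infty(M),
\]
defines a linear functional of norm at most $C\|b\|$ on a subspace of $L^2(M)\oplus\ell^2$. Represent it by a pair $(v,(a_k))$ of norm at most $C\|b\|$, and put $e=\sum a_ke_k$. Then, as distributions,
\[
\db^*b=\Box_bv+\db^*e .
\]
The sum defining $e$ is locally finite. So $e$ is smooth, and each of its $C^l$ norms on a compact set is bounded by a multiple of $\|b\|$. Hence $\Box_bv$ is smooth, and Proposition \ref{regular} applies to $v$. Let $r$ be the section associated with $-(\db v+e)$. It satisfies the stated bound, and $\sigma+r$ is closed by \eqref{dsigma}.
\end{proof}

\begin{prop}\label{sections}
Assume the global estimate. Then there is a CR immersion $\Phi:M\to\CP^3$ with $\Phi^*\mathcal O(1)\cong K$, such that the CR sections of $\Phi^*\mathcal O(1)$ are the closed sections of $K$. This bundle has enough sections.
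\end{prop}

\begin{proof}
\emph{Step 1: approximate solutions.} Fix $p\in M$ and local coordinates $x$ centered at $p$. As in \cite{BdM}, there are smooth functions $z,w$ near $p$, vanishing at $p$, such that $Z_{\bar1}z$ and $Z_{\bar1}w$ vanish to infinite order at $p$, and
\[
dz\wedge dw\neq0,\qquad\operatorname{Re}w\geq c|x|^2\quad(c>0).
\]
Indeed, formal power series solutions and Borel's lemma give an embedding of a neighborhood of $p$ in $\C^2$ which is CR to infinite order at $p$. Its image is strictly pseudoconvex there, and a quadratic change of coordinates makes it strongly convex.

Let $\kappa$ be the $\theta\wedge\theta^1$ component of $dz\wedge dw$. Then $\kappa(p)\neq0$, and $d\kappa$ vanishes to infinite order at $p$. Let $\chi$ be a cutoff with small support, equal to $1$ near $p$. For a holomorphic function $h(z,w)$,
\begin{equation}\label{flat}
d(\chi h\kappa)=h\beta_0+h_z\beta_1+h_w\beta_2,
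\end{equation}
where the $\beta_i$ are fixed $3$-forms, supported in $\operatorname{supp}\chi$, which vanish to infinite order at $p$.

\emph{Step 2: a singular section.} Take $\sigma=\chi w^{1/4}\kappa$. This is continuous, and it is not differentiable at $p$, since $|w|^{1/4}\geq c^{1/4}|x|^{1/2}$. Each derivative of $w^{1/4}$ or $w^{-3/4}$ grows at most like a power of $1/|x|$. So the right side of \eqref{flat} extends smoothly across $p$. As $\sigma$ is bounded, this extension is $d\sigma$ in the sense of distributions. Proposition \ref{correct} gives a continuous closed section $\sigma+r$ which is not differentiable at $p$.

\emph{Step 3: peak sections.} For $g\in\{1,z,w\}$ and $\lambda\to\infty$, put $\sigma_g=\chi ge^{-\lambda w}\kappa$. By \eqref{flat} and the bound $|e^{-\lambda w}|\leq e^{-c\lambda|x|^2}$, every $C^l$ norm of $d\sigma_g$ decays faster than any power of $\lambda$. Also $\|\sigma_g\|=O(\lambda^{-3/4})$ for $g=1$, and $\|\sigma_g\|=O(\lambda^{-5/4})$ for $g=z,w$. Proposition \ref{correct} gives smooth closed sections $\sigma_g+r_g$. On every compact set $L$,
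\[
\|r_1\|_{C^1(L)}=O(\lambda^{-3/4}),\qquad\|r_z\|_{C^1(L)}+\|r_w\|_{C^1(L)}=O(\lambda^{-5/4}).
\]

Let $\mathcal K$ be the Fr\'echet space of smooth closed sections of $K$. The section with $g=1$ tends to $\kappa(p)$ at $p$, and to $0$ at any $q\neq p$. The same construction applies at $q$. So the evaluation map $\mathcal K\to K_p\oplus K_q$ is onto.

For a section $a\kappa$ put $j_p(a\kappa)=(a,Z_1a,Ta)(p)\in\C^3$. The jets of our three sections, for $g=1,z,w$, are
\begin{gather*}
\big(1+o(1),\,O(\lambda),\,O(\lambda)\big),\\
(0,Z_1z,Tz)(p)+O(\lambda^{-5/4}),\qquad(0,Z_1w,Tw)(p)+O(\lambda^{-5/4}).
\end{gather*}
Their determinant tends to $(Z_1z\,Tw-Z_1w\,Tz)(p)\neq0$. Thus $j_p:\mathcal K\to\C^3$ is onto. Whether a set of jets spans $\C^3$ does not depend on the local frames used.

\emph{Step 4: the immersion.} Let $L$ be a compact subset of a frame neighborhood. The quadruples in $\mathcal K^4$ whose jets span $\C^3$ at every point of $L$ form an open set. To see that it is dense, choose a finite-dimensional $V\subset\mathcal K$ whose jets span at each point of a neighborhood $U$ of $L$. For fixed $s\in\mathcal K^4$, the map $(p,s')\mapsto j_p(s+s')$ is a submersion from $U\times V^4$ to the complex $3\times4$ matrices. The matrices of rank at most $2$ form a finite union of submanifolds of real codimension at least $4$. Since $\dim M=3$, Sard's theorem shows that these are avoided for almost every $s'$.

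By Baire's theorem there are $s_0,\dots,s_3\in\mathcal K$ whose jets span at every point of $M$. Then $\Phi=[s_0:\dots:s_3]$ is a CR immersion and $\Phi^*\mathcal O(1)\cong K$. A continuous section $s$ is closed exactly when the quotients $s/s_i$ are CR where they are defined. Steps 2 and 3 show that there are enough sections.
\end{proof}

\section{Construction of the filling}\label{filling}

We now continue $\Phi$ and all the sections analytically, as far as they go together. Fix $N\geq2$ and an index set $\mathcal S$.

\begin{de}
An \emph{element} is a locally closed two-dimensional complex submanifold $\Sigma\subset\CP^N$, together with a family $(h_s)_{s\in\mathcal S}$ of holomorphic sections of $\mathcal O(1)|_\Sigma$. Two elements have the same \emph{germ} at a common point if the submanifolds, and all the sections, agree in one neighborhood of that point. We denote the set of all germs by $\Y$.
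\end{de}

The sets of germs of single elements are a basis for a topology on $\Y$, and they give holomorphic charts. The space $\Y$ is Hausdorff. Indeed, suppose that two elements through $x$ have the same germs at points $x_j\to x$. Then they have the same tangent plane at $x$, so near $x$ they are graphs over one ball. By the identity theorem they agree there.

Let $G$ be the bundle of complex $2$-planes in $T\CP^N$. It is a projective manifold; fix a K\"ahler form $\omega_G$ on it. The map $\nu:\Y\to G$ which sends a germ to its base point and tangent plane is a holomorphic immersion. So $\omega_0=\nu^*\omega_G$ is a K\"ahler form on $\Y$, and in particular each component of $\Y$ is second countable. In general $\omega_0$ is not complete.

We use the following classical facts on unramified Riemann domains over $\C^2$; see \cite{JP}. The boundary distance $\delta(y)$ is the radius of the largest ball about $y$ which projects bijectively onto a Euclidean ball. By Oka's theorem, a Riemann domain is Stein if and only if $-\log\delta$ is plurisubharmonic, and it is enough that this hold where $\delta$ is less than some positive constant. By the Cartan--Thullen theorem and Oka's theorem, the maximal domain of simultaneous continuation of a family of holomorphic functions is Stein.

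\begin{prop}\label{complete}
Every component of $\Y$ has a complete K\"ahler metric.
\end{prop}

\begin{proof}
\emph{Step 1: Stein pieces.} Let $a$ run through the finitely many choices of a standard affine chart of $\CP^N$ together with two of its coordinates. Let $\pi_a$ be the corresponding projection to $\C^2$. Let $G_a\subset G$ consist of the planes over that chart on which $d\pi_a$ is injective. The sets $G_a\cong\C^{N+2(N-2)}$ cover $G$. Choose Euclidean balls
\[
B_a\Subset B_a'\Subset B_a''\Subset G_a
\]
such that the $B_a$ still cover $G$.

A germ in $\nu^{-1}(G_a)$ is the same thing as a germ of a family of holomorphic functions on $\C^2$: the remaining $N-2$ coordinates and the $h_s$. So each component of $\nu^{-1}(G_a)$ is a maximal domain of simultaneous continuation, and is Stein. The components of $\Y_a=\nu^{-1}(B_a'')$ are then Stein as well. Let $\delta_a$ be the boundary distance of the Riemann domain $\pi_a:\Y_a\to\C^2$. The function $\varphi_a=-\log\delta_a$ is continuous and plurisubharmonic. It is bounded below, since $\pi_a(\Y_a)$ is bounded.

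\emph{Step 2: comparison.} We claim that there is a constant $C_0$ with
\begin{equation}\label{compare}
|\varphi_a(y)-\varphi_b(y)|\leq C_0\qquad\text{whenever }\nu(y)\in B_a'\cap B_b' .
\end{equation}
Note that $B_a'\cap B_b'$ is relatively compact in $G_a\cap B_b''$. This makes the constants below independent of $y$.

Put $\delta=\delta_a(y)$, and let $D_\rho$ be the ball of radius $\rho$ about $\pi_a(y)$. Let $\sigma:D_\delta\to\Y_a$ be the inverse of $\pi_a$ through $y$. The map $\nu\circ\sigma$ takes values in the ball $B_a''$. By the Schwarz lemma,
\[
|\nu\circ\sigma-\nu(y)|\leq C\epsilon\quad\text{on }D_{\epsilon\delta}.
\]
For small $\epsilon$ it follows that $\sigma(D_{\epsilon\delta})\subset\Y_b$. The Jacobian matrix of $\pi_b\circ\sigma$ is $\Lambda\circ\nu\circ\sigma$, where
\[
\Lambda(\Pi)=d\pi_b\circ(d\pi_a|_\Pi)^{-1}
\]
is a fixed holomorphic map from $G_a\cap G_b$ to $GL_2(\C)$. So, for a fixed small $\epsilon$, the derivative of $\Lambda(\nu(y))^{-1}\pi_b\circ\sigma$ is within $1/2$ of the identity on $D_{\epsilon\delta}$. Therefore $\pi_b\circ\sigma$ is injective on $D_{\epsilon\delta}$, and its image contains a ball of radius $c\delta$ about $\pi_b(y)$. This gives $\delta_b(y)\geq c\,\delta_a(y)$, and \eqref{compare} follows by symmetry.

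\emph{Step 3: patching.} We glue the $\varphi_a$ by the familiar maximum construction for functions with bounded differences; compare \cite{D}. Choose $\chi_a\in C_c^\infty(B_a')$ with $0\leq\chi_a\leq1$ and $\chi_a=1$ on $B_a$. Put
\[
\varphi(y)=\max\big\{\varphi_a(y)+(C_0+1)\chi_a(\nu(y))\ :\ \nu(y)\in B_a'\big\}.
\]
By \eqref{compare}, an index with $\chi_a(\nu(y))=0$ never attains the maximum. So the set of competing indices may be taken to be locally constant. Hence $\varphi$ is continuous and bounded below, and $dd^c\varphi\geq-C_1\omega_0$ for some constant $C_1>0$.

By Richberg's theorem \cite{R} (see \cite[Section 2]{D} for this form), on each component $\varphi$ is uniformly approximable by smooth functions $\psi$ with $dd^c\psi\geq-(C_1+1)\omega_0$. Adding a constant, we obtain such a $\psi$ with $\psi\geq\max(\varphi,1)$. Since
\[
dd^c(\psi-\log\psi)=(1-\psi^{-1})\,dd^c\psi+d\log\psi\wedge d^c\log\psi,
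\]
the closed form $\omega=(C_1+2)\omega_0+dd^c(\psi-\log\psi)$ satisfies
\begin{equation}\label{lower}
\omega\geq\omega_0+d\log\psi\wedge d^c\log\psi .
\end{equation}

\emph{Step 4: completeness.} Let $y(t)$, $0\leq t<1$, be a path of finite $\omega$-length. By \eqref{lower}, $\psi$ is bounded along it, and $\nu(y(t))$ has finite length in $G$. So $\nu(y(t))$ converges to a point of some $B_a$. For $t$ near $1$ we then have $\varphi_a\leq\varphi\leq\psi$ on the path, so $\delta_a(y(t))\geq c>0$. The projection $\pi_a(y(t))$ also has finite length. Hence a tail of the path lies in the closed ball of radius $c/2$ about one of its points, which is a compact subset of $\Y_a$. So the path converges, and $\omega$ is complete.
\end{proof}

It remains to attach $M$ to $\Y$ as a boundary. The two conditions in the definition of enough sections are what make the resulting space Hausdorff.

\begin{prop}\label{attach}
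Let $\Phi:M\to\CP^N$ be a CR immersion such that $\Phi^*\mathcal O(1)$ has enough sections. Then $M$ has a complete K\"ahler filling.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of all continuous CR sections of $\Phi^*\mathcal O(1)$, and form $\Y$ with this index set.

\emph{Step 1: boundary charts.} Let $p\in M$. The differentials at $p$ of the affine coordinates of $\Phi$ lie in the span of $\theta$ and $\theta^1$. They span it, because $\Phi$ is an immersion. So for some $a$, the map $F_p=\pi_a\circ\Phi$ is a CR diffeomorphism from a neighborhood of $p$ onto a strictly pseudoconvex hypersurface of $\C^2$.

Let $X_p$ be the open pseudoconvex side of this hypersurface in a small ball about $F_p(p)$. Let $X_p'$ be the union of $X_p$ with the part $F_p(M_p)$ of the hypersurface in that ball. By Lewy's extension theorem \cite{Bo,BER}, the ball can be chosen so that every continuous CR function on our neighborhood of $p$ extends from $F_p(M_p)$ to a continuous function on $X_p'$, holomorphic on $X_p$. The extension is unique, and it is smooth on $X_p'$ if the function is smooth.

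Apply this to the coordinates of $\Phi$ and to all $s\in\mathcal S$, using the affine trivialization of $\mathcal O(1)$. We obtain an element which is a graph over $X_p$, and hence an open holomorphic embedding $\iota_p:X_p\to\Y$. Extend $\iota_p$ by $F_p^{-1}$ on the boundary. This gives an injection of $X_p'$ into the disjoint union $\Y\sqcup M$.

\emph{Step 2: compatibility.} Let $m\in M_p\cap M_q$. By Lewy's theorem, $F_q\circ F_p^{-1}$ extends to a smooth map $\tau$ on a neighborhood of $F_p(m)$ in $X_p'$, holomorphic in the interior. At $F_p(m)$ the differential of $\tau$ is complex linear and injective on a real hyperplane, so it is invertible. By the invariance of the Levi form, $\tau$ takes the pseudoconvex side to the pseudoconvex side. So, after shrinking, it is a diffeomorphism onto a neighborhood of $F_q(m)$ in $X_q'$. By uniqueness of the extensions, $\iota_q\circ\tau=\iota_p$ near $F_p(m)$.

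Choose countably many points $p$ such that the $M_p$ cover $M$. Let $Y$ be the union of the components of $\Y$ which meet the corresponding sets $\iota_p(X_p)$. The charts of $Y$ and the maps $\iota_p$ form an atlas on $\overline Y=Y\sqcup M$. With this atlas $\overline Y$ is second countable, and it has all the properties of a filling except possibly the Hausdorff property. The base point map to $\CP^N$ and the sections $h_s$ extend continuously to $\overline Y$, with boundary values $\Phi$ and $s$.

\emph{Step 3: $\overline Y$ is Hausdorff.} Since $Y$ is open and Hausdorff, it suffices to show that a sequence $y_j$ converging to $p\in M$ has no second limit.

Suppose that $y_j$ also converges to $q\in M$. By continuity, every $s\in\mathcal S$ which vanishes at $q$ vanishes at $p$. Condition (i) gives $q=p$.

Suppose next that $y_j$ also converges to $y\in Y$. For large $j$ we have $y_j=\iota_p(x_j)$, where $x_j\in X_p$ and $x_j\to F_p(p)$. The extension of $\Phi$ is $C^1$ up to the boundary, so $\nu(y)=\lim\nu(y_j)$ lies in $G_a$. Therefore $y$ is represented by an element $(\Sigma,(h_s))$ which is a graph over a ball $D$ about $F_p(p)$. Take $D$ so small that $D\cap X_p$ is connected. This element agrees with the element of Step 1 near $x_j$ for large $j$, and so over all of $D\cap X_p$. Passing to boundary values, we find that $s=h_s\circ\Phi$ near $p$, for every $s\in\mathcal S$. So every $s$ is smooth near $p$, contrary to condition (ii).

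Thus $\overline Y$ is a filling. By Proposition \ref{complete}, its interior has a complete K\"ahler metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{globalprop} and \ref{sections} show that (1) implies (5), with $N=3$. Proposition \ref{attach} shows that (5) implies (2), and Proposition \ref{suff} shows that (2) implies (1).

Clearly (1) implies (3), and (3) implies (4) by Proposition \ref{index}. Finally assume (4), and let $U\Subset M$ be open. The manifold $U$ satisfies the global estimate with an empty family $(e_k)$. Applying Propositions \ref{sections}, \ref{attach} and \ref{suff} to $U$, we get $P_4\geq0$ on $U$. Every test function is supported in such a $U$, so (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
In case (a) the domain is Stein, so its union with $M$ is a complete K\"ahler filling. In case (b), the quotient of the ball with its complex hyperbolic metric is the interior of one.

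In case (c) we check (5). Affine functions separate points. For $p\in M$, let $\ell$ be a complex affine function with $\ell(p)=0$ whose real part is positive on the rest of the closed convex domain. Near $p$ we have $\operatorname{Re}\ell(x)\geq c|x-p|^2$ on $M$. So $\ell^{1/4}$ is a continuous CR function which is not differentiable at $p$.
\end{proof}

\section{Hypersurfaces of $\C^2$ and their deformations}\label{hyp}

Suppose that $\overline Y$ is a filling as in Theorem \ref{main2}(c). By attaching short outward normal segments along $M$, we enlarge it to a Riemann domain $\widetilde Y$ over $\C^2$ in which $M$ is a closed hypersurface. For a small real function $\zeta\in C_c^\infty(M)$, let $M_\zeta\subset\widetilde Y$ be the graph of $\zeta$ along the outward normal. Let $Y_\zeta$ be the open set obtained from $Y$ by moving its boundary from $M$ to $M_\zeta$.

\begin{prop}\label{bump}
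Let $L\subset M$ be compact. If $\zeta$ is supported in $L$ and is sufficiently small in $C^2$, then $Y_\zeta$ is Stein.
\end{prop}

\begin{proof}
The hypersurface $M_\zeta$ is strictly pseudoconvex, and $Y_\zeta$ coincides with $Y$ outside a compact set $E\subset\widetilde Y$. Let $\delta$ and $\delta_\zeta$ be the boundary distances of $Y$ and $Y_\zeta$. Fix a small $\rho>0$, and consider the points where $\delta_\zeta<\rho$. At distance more than $\rho$ from $E$, we have $\delta_\zeta=\delta$. At distance less than $2\rho$ from $E$, the function $\delta_\zeta$ is the distance to the strictly pseudoconvex hypersurface $M_\zeta$. In both regions $-\log\delta_\zeta$ is plurisubharmonic. So $Y_\zeta$ is Stein, by Oka's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume (a). The form $\Phi^*(dz_1\wedge dz_2)$ is a nowhere vanishing closed section of $K$. Dividing the sections given by Propositions \ref{globalprop} and \ref{sections} by it, we get (b).

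Assume (b). Apply the construction of Proposition \ref{attach} to $\Phi:M\to\C^2\subset\CP^2$, and remove from $Y$ the germs based on the line at infinity. What remains is again a filling, immersed in $\C^2$ by the base point map. Its interior is a countable union of components of $\nu^{-1}(G_a)$, where $G_a=\C^2$. These are Stein, by Step 1 in the proof of Proposition \ref{complete}. This gives (c).

Assume (c), and let $U\Subset M$. Choose a small $\zeta\geq0$ which is positive on $\overline U$. By Proposition \ref{bump}, $Y_\zeta$ is a Stein manifold containing $Y\cup\overline U$. The boundary of $Y$ in $Y_\zeta$ is $M'=\{\zeta>0\}\subset M$. Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion of $Y_\zeta$. By Sard's theorem we may subtract a constant so that $\varphi<0$ on $\overline U$, and $\{\varphi=0\}$ is a regular level transverse to $M'$.

Let $\varrho$ be a defining function for $Y$ in $Y_\zeta$ which is strictly plurisubharmonic near the compact set $M'\cap\{\varphi\leq1\}$. Let $\max_\epsilon$ be a regularized maximum, equal to the maximum when its arguments differ by at least $\epsilon$. For small $\epsilon$, the set
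\[
\{\max\nolimits_\epsilon(\varrho,\varphi)=0\}
\]
is a compact, smooth, strictly pseudoconvex hypersurface which contains $U$. It is embeddable, since $Y_\zeta$ is Stein. This gives (d).

Finally, (d) implies (a) by Theorem \ref{tak}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deform}]
Let $I$ be the set of $t$ with $P_4^t\geq0$. It contains $0$. It is closed, since the Paneitz form of a fixed test function is continuous in $t$.

Let $t_0\in I$, and take the filling of $\Phi_{t_0}$ given by Theorem \ref{main2}(c). For $t$ near $t_0$, the map $\Phi_t$ lifts to an embedding of $M$ in $\widetilde Y$. Its image is $M_\zeta$, where $\zeta$ is $C^2$-small and supported in a fixed compact set. By Proposition \ref{bump}, $\Phi_t$ satisfies (c), so $t\in I$. Thus $I$ is also open, and $I=[0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cover}]
If the covering extends over $\overline\Omega$, a complete K\"ahler metric on $\Omega$ lifts to the extension. Then $P_4\geq0$ by Theorem \ref{main}.

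Conversely, suppose that $P_4\geq0$ on $M$. By Theorem \ref{main2}, the continuous CR functions separate the points of $M$. By Lewy's theorem and the compactness of $\partial\Omega$, they all extend holomorphically to the induced covering of a thin collar $X\subset\Omega$ of $\partial\Omega$. The envelope of holomorphy of $X$ is $\Omega$, by Hartogs' theorem.

Kerner's theorem (\cite{Ke}; see also \cite{NS}) says that a holomorphic germ which continues along every path in a domain of $\C^n$ also continues along every path in the envelope of holomorphy. Now take a loop in $\partial\Omega$ which is contractible in $\overline\Omega$, and lift it to $M$. By the monodromy theorem, no continuous CR function separates the endpoints of the lift. So the lift is closed.

Hence the kernel of $\pi_1(\partial\Omega)\to\pi_1(\overline\Omega)$ acts trivially on the fiber. This homomorphism is onto, because $\overline\Omega$ is obtained from a collar of $\partial\Omega$ by attaching handles of index at least $2$. So the action on the fiber descends to $\pi_1(\overline\Omega)$, and it defines the required extension.
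\end{proof}

We finish by verifying Example \ref{spiral}. It is a noncompact relative of the tori studied in \cite{Ba,HT}.

We have $\gamma_t'=(1+t^2\phi)\,n'$. So $\gamma_t$ has normal $n$ and positive curvature, and $\Phi_t$ is a strictly pseudoconvex immersion with the stated contact form. For $t\neq0$, the function $|\gamma_t|^2=(1+t^2\phi)^2+t^4$ is strictly increasing in $\phi$, so $\Phi_t$ is an embedding. For $t=0$, $\Phi_0$ embeds $M$ as an open subset of the closed hypersurface
\[
(\log|z_1|)^2+(\log|z_2|)^2=1 .
\]
Hence $P_4^0\geq0$.

Let $t\neq0$. As $\phi\to0$, the point $\gamma_t(\phi)$ tends to $q=(1,t^2)$. For $0<\phi\leq2\pi$,
\[
q\cdot n(\phi)=\cos\phi+t^2\sin\phi<1+t^2\phi=\gamma_t(\phi)\cdot n(\phi).
\]
So $q$ lies in the interior $H$ of the convex hull of the curve. Therefore $\gamma_t(\phi)\in H$ for small $\phi$.

A continuous CR function $f$ is annihilated by $\partial_\phi+i\gamma_t'\cdot\partial_x$. Its Fourier coefficients in $x$ are therefore $c_\xi e^{\xi\cdot\gamma_t(\phi)}$, $\xi\in\mathbb Z^2$, with constants $c_\xi$. For each $\phi$ these coefficients are bounded in $\xi$. So the Laurent series $\sum c_\xi z^\xi$ converges locally uniformly on the set where $(\log|z_1|,\log|z_2|)\in H$. Thus every such $f$ is smooth where $\phi$ is small, and $M$ does not have enough CR functions. By Theorems \ref{main2} and \ref{main}, $P_4^t$ has infinite index on some relatively compact open set.

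\section{Further Remarks}

Condition (1) of Theorem \ref{main} is tested on one compactly supported function at a time. This has two consequences for fillings whose statements do not involve $P_4$. First, if every relatively compact open subset of $M$ has a complete K\"ahler filling, then so does $M$. Second, the class of strictly pseudoconvex structures on $M$ which have a complete K\"ahler filling is closed under $C^\infty$ convergence on compact sets. In neither statement is any relation among the given fillings required.

We have proved the equivalence of $P_4\geq0$ with condition (d) of Theorem \ref{main2} only for manifolds immersed in $\C^2$. For an abstract noncompact $M$, condition (d) still implies $P_4\geq0$, but we do not know the converse. We also do not know whether $P_4\geq0$ forces the relatively compact open subsets of $M$ to embed in an affine space. The difficulty is that the method of Section \ref{canonical} produces sections of $K$, and their quotients may have poles.

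\begin{thebibliography}{CaCY}

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Univ. Press, 1999.

\bibitem[Ba]{Ba} D. E. Barrett, A remark on the global embedding problem for three-dimensional CR manifolds, \emph{Proc. Amer. Math. Soc.} 102 (1988), 888--892.

\bibitem[BG]{BG} R. Beals and P. Greiner, \emph{Calculus on Heisenberg Manifolds}, Ann. of Math. Studies 119, Princeton Univ. Press, 1988.

\bibitem[Bo]{Bo} A. Boggess, \emph{CR Manifolds and the Tangential Cauchy--Riemann Complex}, CRC Press, 1991.

\bibitem[BdM]{BdM} L. Boutet de Monvel, Int\'egration des \'equations de Cauchy--Riemann induites formelles, \emph{S\'eminaire Goulaouic--Lions--Schwartz} 1974--1975, Exp. 9.

\bibitem[CaCY]{CaCY} J. S. Case, S. Chanillo and P. Yang, The CR Paneitz operator and the stability of CR pluriharmonic functions, \emph{Adv. Math.} 287 (2016), 109--122.

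\bibitem[CCY1]{CCY1} S. Chanillo, H.-L. Chiu and P. Yang, Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants, \emph{Duke Math. J.} 161 (2012), 2909--2921.

\bibitem[CCY2]{CCY2} S. Chanillo, H.-L. Chiu and P. Yang, Embedded three-dimensional CR manifolds and the non-negativity of Paneitz operators, \emph{Contemp. Math.} 599 (2013), 65--82; arXiv:1208.5230.

\bibitem[Cu]{Cu} S. N. Curry, A smooth counterexample to the Trautman conjecture, arXiv:2609.03198.

\bibitem[D]{D} J.-P. Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} 1 (1992), 361--409.

\bibitem[FS]{FS} G. B. Folland and E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, \emph{Comm. Pure Appl. Math.} 27 (1974), 429--522.

\bibitem[GL]{GL} C. R. Graham and J. M. Lee, Smooth solutions of degenerate Laplacians on strictly pseudoconvex domains, \emph{Duke Math. J.} 57 (1988), 697--720.

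\bibitem[G]{G} H. Grauert, Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik, \emph{Math. Ann.} 131 (1956), 38--75.

\bibitem[H]{H} K. Hirachi, Scalar pseudo-Hermitian invariants and the Szeg\H{o} kernel on three-dimensional CR manifolds, in \emph{Complex Geometry (Osaka, 1990)}, Dekker, 1993, 67--76.

\bibitem[HT]{HT} P. T. Ho and Y. Takeuchi, Non-embeddable torus and CR Paneitz operator, arXiv:2606.24508.

\bibitem[J]{J} H. Jacobowitz, The canonical bundle and realizable CR hypersurfaces, \emph{Pacific J. Math.} 127 (1987), 91--101.

\bibitem[JP]{JP} M. Jarnicki and P. Pflug, \emph{Extension of Holomorphic Functions}, de Gruyter, 2000.

\bibitem[Ke]{Ke} H. Kerner, \"Uberlagerungen und Holomorphieh\"ullen, \emph{Math. Ann.} 144 (1961), 126--134.

\bibitem[K1]{K1} J. J. Kohn, Estimates for $\bar\partial_b$ on pseudoconvex CR manifolds, \emph{Proc. Sympos. Pure Math.} 43 (1985), 207--217.

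\bibitem[K2]{K2} J. J. Kohn, The range of the tangential Cauchy--Riemann operator, \emph{Duke Math. J.} 53 (1986), 525--545.

\bibitem[Le]{Le} J. M. Lee, Pseudo-Einstein structures on CR manifolds, \emph{Amer. J. Math.} 110 (1988), 157--178.

\bibitem[NS]{NS} S. Nemirovski and R. Shafikov, Uniformization of strictly pseudoconvex domains I, \emph{Izv. Math.} 69 (2005), 1189--1202.

\bibitem[O]{O} T. Ohsawa, On complete K\"ahler domains with $C^1$-boundary, \emph{Publ. Res. Inst. Math. Sci.} 16 (1980), 929--940.

\bibitem[R]{R} R. Richberg, Stetige streng pseudokonvexe Funktionen, \emph{Math. Ann.} 175 (1968), 257--286.

\bibitem[T1]{T1} Y. Takeuchi, Nonnegativity of the CR Paneitz operator for embeddable CR manifolds, \emph{Duke Math. J.} 169 (2020), 3417--3438.

\bibitem[T2]{T2} Y. Takeuchi, CR Paneitz operator on non-embeddable CR manifolds, arXiv:2407.16185.

\bibitem[T3]{T3} Y. Takeuchi, CR Paneitz operator and embeddability, arXiv:2506.19215.

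\bibitem[T4]{T4} Y. Takeuchi, Lower bounds for the critical CR GJMS operator, arXiv:2609.26371.

\bibitem[Y]{Y} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, \emph{Indiana Univ. Math. J.} 25 (1976), 659--670.

\end{thebibliography}

\end{document}
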